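\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\codim}{codim}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\D{\mathcal D}
\def\LL{\mathcal L}

\begin{document}

\title[On the monodromy of degenerating families]{On the arithmeticity of monodromy for degenerating families of simple abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\to S$ be a degenerating family of complex abelian varieties of dimension $g$ whose very general member is simple. Griffiths and Schmid asked whether monodromy groups are arithmetic, and there are counterexamples even among such families. We prove that all these counterexamples have few moduli: the monodromy is arithmetic as soon as the family has $g+h-1$ moduli, where $h\le g$ is the smallest multiplicity occurring in the action of the centre of the endomorphism algebra on the Lie algebra. The Zariski closure of the monodromy is not prescribed.
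\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the size of the monodromy group of a family of abelian varieties. We begin by fixing the notation.

Let $S$ be a smooth connected complex quasiprojective variety and $A\to S$ a polarized abelian scheme of relative dimension $g$. Choose a very general point $s\in S$, put $V=H_1(A_s,\Q)$, and let $\psi$ be the symplectic form given by the polarization. The {\bf monodromy group} $\Lambda$ is the image of $\pi_1(S,s)$ in $\Sp(V)$. Let $G$ be the identity component of its Zariski closure. The group $\Lambda$ is {\bf arithmetic} if it is commensurable with $G(\Z)$, and {\bf thin} otherwise.

The {\bf number of moduli} $m$ is the dimension of the image of $S$ in the moduli space of polarized abelian varieties. The family {\bf degenerates} if the closure of this image is not compact. In that case some local monodromy at infinity has a nontrivial unipotent power, so $G$ is isotropic over $\Q$.

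The family is {\bf simple} if $A_s$ is simple. Then $E=\End(A_s)\otimes\Q$ is a division algebra, and its centre $F$ is a number field. The Lie algebra of $A_s$ is a sum of eigenspaces indexed by the embeddings $\sigma:F\to\C$. We put
$$h=\min_\sigma\ \dim_\C \mathrm{Lie}(A_s)^\sigma,\qquad\text{so that}\qquad h\le g/[F:\Q].$$

Griffiths and Schmid \cite{GS} asked whether the monodromy group of an algebraic family is arithmetic. Here are some situations where it is.
\begin{enumerate}
\item The base dominates a Shimura variety, or is a general linear section of one to which a Lefschetz theorem applies.
\item Explicit elements of $\Lambda$ are available. This is the case for hyperelliptic curves \cite{AC}, for Prym representations \cite{Lo}, and for cyclic covers of the line with many branch points \cite{V2}.
\end{enumerate}
In general the answer is no \cite{DM,No}. Sarnak \cite[\S3.5]{Sar} observes that large families have nearly always turned out to be arithmetic when their monodromy could be computed. The problem we address is whether the size of a family, by itself, forces arithmeticity.

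An example shows what has to be excluded. Take a Teichm\"uller curve in genus two whose Jacobians have multiplication by a real quadratic field $F$ \cite{Mc}. This family is simple and degenerates. Its monodromy is Zariski dense in $\SL_2(\R)\times\SL_2(\R)$, and it is thin because one of its two projections is discrete. Here $g=2$, $h=1$ and $m=1=g+h-2$. Our main result says that one more modulus is always enough.

\begin{THM}\label{main}
Let $A\to S$ be a simple family which degenerates, or more generally a simple family for which $G$ is isotropic over $\Q$. If
$$m\ \ge\ g+h-1,$$
then its monodromy group is arithmetic. If $G$ has $\Q$-rank one, it suffices that $m\ge g$.
\end{THM}

The bound is at most $2g-1$, and it decreases towards $g$ as the centre grows. By contrast, the ambient Shimura variety typically has dimension quadratic in $g$.

There is a sharper statement for Shimura varieties of PEL type. Let $L$ be the centralizer of $E$ in $\Sp(V)$. We call a simple family {\bf full} if $G$ is the derived group of the identity component $L^0$. Let $E^+\subset E$ be the subspace fixed by the Rosati involution, and put
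$$w=\dim_\Q E,\qquad u=\dim_\Q E^+,\qquad e^2=[E:F],\qquad c=g-w+u\le g.$$
Let $r$ be the Witt index of $V$, that is, the largest dimension over $E$ of a totally isotropic $E$-subspace.

\begin{THM}\label{pel}
A full simple family has arithmetic monodromy in each of the following cases:
\begin{enumerate}
\item $r\ge2$ and $m\ge c+h-2e^2+1$;
\item $r=1$, $u\ge2$ and $m\ge c$.
\end{enumerate}
\end{THM}

For instance, consider a Shimura variety of signature $(p,q)$, $p\ge q\ge 2$, over an imaginary quadratic field. It has dimension $pq$, and its thin subvarieties with Zariski dense monodromy have dimension less than $p+2q-2$ (Corollary \ref{unitary}). For families of curves we obtain an optimal bound (Corollary \ref{curves}).

\begin{remark}
Simplicity cannot be omitted, since the product of a thin family with a large family is thin. The example above shows that $g+h-1$ cannot be replaced by $g+h-2$, but we do not claim that the bound is optimal for every $g$. Our method says nothing when $G$ is anisotropic.
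\end{remark}

Here is the plan of the proof. The classification of symplectic representations reduces Theorem \ref{main} to Theorem \ref{pel}. For the latter we must find many unipotent elements in $\Lambda$, with no prior knowledge of the boundary of $S$.

Write $V=P\oplus Q$, where $P$ is a hyperbolic plane over $E$. On the locus $Z\subset S$ where this is a decomposition of Hodge structures, the family is isogenous to a product $A_P\times A_Q$. By the Ax--Schanuel theorem, $A_P$ has all its moduli on $Z$ for an open set of planes $P$. So $A_P$ degenerates on $Z$ in every possible direction. The difficulty is that $A_Q$ may degenerate at the same time, and then we lose control of the local monodromy.

We resolve this with a Chern class of the Hodge bundle of $A_Q$. This class is positive on the general fibre of the moduli map of $A_P$, and it vanishes on every divisor along which $A_Q$ degenerates. Hence each fibre at infinity has a component along which only $A_P$ degenerates. The resulting local monodromies act trivially on $Q$. By moving $P$ we obtain lattices in two opposite unipotent radicals, and these generate an arithmetic group.

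Several ingredients come from earlier work.
\begin{itemize}
\item Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST} use intersections with loci of products to show that Hodge generic subvarieties of dimension at least $g$, in noncompact special subvarieties of this kind, are not compact. This builds on \cite{KU}; see also \cite{CP,ES}. Their argument gives a degeneration, whereas we need degenerations with prescribed monodromy.
\item The vanishing of $\lambda_g$ on the boundary is classical (see \cite{vdG}), and so is the positivity of the Chern forms of the Hodge bundle \cite{Gr}. These forms are related to Hodge loci in \cite{TT}. What we add is their use in Proposition \ref{reduction}.
\item Proving arithmeticity through unipotent radicals, and using units to enlarge a unipotent subgroup, is Venkataramana's method \cite{V1,V2}.
\item For divisors in moduli spaces of curves and of abelian varieties, Hain \cite{Ha} proved that the profinite monodromy has finite index. A thin group can have this property too.
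\end{itemize}

\section{Simple families with isotropic monodromy}

Until the proof of Theorem \ref{main} is complete, the family is simple and $G$ is isotropic. This covers Theorem \ref{pel}, since a full family with $r\ge1$ has nontrivial unipotent elements in $G(\Q)$ (see \S\ref{planes}).

\subsection{The algebraic monodromy group}
We view a Hodge structure on $V$ as a complex structure $J$ on $V_\R$. Let $M$ be the Mumford--Tate group of $A_s$, and let $\D$ be the $M(\R)^+$-orbit of its Hodge structure. It is a Hermitian symmetric domain. We have $E=\End_M(V)$, and $G$ is normal in $M^{\rm der}$ \cite{An}.

\begin{prop}\label{structure}
The group $G$ equals $M^{\rm der}$ and is $\Q$-almost simple, and $h\ge1$. Moreover, either $\dim\D\le g$ or the family is full.
\end{prop}

\begin{proof}
The $M$-module $V$ is irreducible, so the irreducible summands $U$ of $V_\C$ are Galois conjugate. Each is a tensor product of representations of the simple factors of $M^{\rm der}_\R$, which are absolutely simple. The Hodge cocharacter is nontrivial exactly on the noncompact factors, and it has only two weights on $V_\C$. So at most one noncompact factor acts nontrivially on a given $U$.

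Let $G'$ be an isotropic $\Q$-simple factor of $G$. All its real factors are noncompact. It acts nontrivially on every $U$, since $V^{G'}=0$. Any other $\Q$-simple factor of $M^{\rm der}$ would have a noncompact real factor, by the minimality of $M$, and this would act nontrivially on some $U$. That is impossible. Hence $G=G'=M^{\rm der}$, and each $U$ is a representation of a single simple factor $\mathfrak g_i$. Both Hodge types occur in $U$, so $h\ge1$.

By the classification of Satake and Deligne (\cite{Sat}, \cite[1.3.9]{De}), $U$ is one of the following, the case being the same for all $U$:
\begin{enumerate}
\item[(a)] the standard representation, or its dual, of $\mathfrak{sl}_\nu$, of $\mathfrak{sp}_\nu$, or of $\mathfrak{so}_\nu$ with $\nu\ge10$ even;
\item[(b)] the representation $\bigwedge^j\C^{n+1}$ of $\mathfrak{su}(n,1)$, with $2\le j\le n-1$;
\item[(c)] a spin or half-spin representation of $\mathfrak{so}(n,2)$, with $n\ge5$.
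\end{enumerate}
Let $V_i$ be the sum of the summands on which $\mathfrak g_i$ acts nontrivially. The $V_i$ are mutually orthogonal symplectic spaces.

In cases (b) and (c), each factor of $\D$ has dimension $n$. We have $\dim U\ge2n$, except in case (c) with $n=5,6$. There $U$ is orthogonal of dimension $8$, so $V_i$ has at least two summands. Thus $\dim V_i\ge2n$ always, and $\dim\D\le g$.

Consider case (a). The Hodge decomposition of $U$ is determined by the action of the $\mathfrak g_i$-component of the Hodge cocharacter. Hence $\End_G(V)=E$. The summands of $V_i$ differ by diagram automorphisms, so they are isomorphic or dual to each other. The centralizer of $E$ in $\mathfrak{sp}(V_i)$ is therefore $\mathfrak{gl}_\nu$ in the case of $\mathfrak{sl}_\nu$ with $\nu\ge3$, and $\mathfrak g_{i,\C}$ in the other cases. So the family is full.
\end{proof}

\subsection{Some reductions}
A dominant morphism of smooth connected varieties maps the fundamental group onto a subgroup of finite index. We use this standard fact freely. We also use the algebraicity of period maps and of arithmetic quotients of Hermitian symmetric domains \cite{Bo}.

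Let $\Gamma$ be the subgroup of $G(\Z)\cap G(\R)^+$ acting trivially on $H_1(A_s,\Z/3)$. It is neat. After a finite \'etale cover, $S$ maps to $\Gamma\backslash\D$. Replacing $S$ by a smooth dense open subset of its image does not change the commensurability class of $\Lambda$.

So we assume from now on that {\bf $S$ is a smooth locally closed subvariety of $\Gamma\backslash\D$ of dimension $m$}. Then $\Lambda$ is the stabilizer in $\Gamma$ of a connected component $\tilde S\subset\D$ of the preimage of $S$.

\subsection{Hyperbolic planes}\label{planes}
Suppose that the family is full, and write $*$ for the Rosati involution. Then $\psi=\mathrm{tr}_{E/\Q}\circ\Psi$ for a unique form $\Psi:V\times V\to E$ with
$$\Psi(ax,by)=a\Psi(x,y)b^*,\qquad \Psi(y,x)=-\Psi(x,y)^*,$$
and $L$ is the isometry group of $\Psi$. Let $\mathfrak l$ be its Lie algebra.

The domain $\D$ is the set of all $E$-linear complex structures on $V_\R$ polarized by $\psi$ \cite[\S4]{Ko}. Its tangent space is
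$$T_J\D=\{X\in\mathfrak l_\R:\ XJ=-JX\}.$$
Every nondegenerate $E$-subspace $Q$ has such a domain $\D_Q$. It is nonempty, by polar decomposition with respect to a scalar product for which $*$ is the adjunction.

For $x,y\in V$ define $x\odot y\in\mathfrak l$ by
$$(x\odot y)(z)=\Psi(z,x)\,y+\Psi(z,y)\,x.$$
This product is symmetric and $\Q$-bilinear, and $(ax)\odot y=x\odot(a^*y)$.

A {\bf hyperbolic plane} is a subspace $P=Ev\oplus Ev'$ with $\Psi(v,v)=\Psi(v',v')=0$ and $\Psi(v,v')=1$. We always write $Q=P^\perp$. Every isotropic vector lies in such a plane, and $Q$ has Witt index $r-1$. For the isotropic line $W=Ev$, put
$$\mathfrak u(W)=\{X\in\mathfrak l:\ \im X\subset W\}.$$
An element of $\mathfrak u(W)$ kills $W\oplus Q$ and sends $v'$ to $av$, for an arbitrary $a\in E^+$. So $U(W)=\exp\mathfrak u(W)$ is a commutative unipotent subgroup of $G$ of dimension $u$.

Fix an embedding $\sigma$ which realizes the minimum $h$. Given $J$, we regard $V_\R$ as a complex vector space, and we write $x\mapsto x^\sigma$ for the projection onto its $\sigma$-eigenspace.

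\begin{lemma}\label{linear}
Let $J\in\D_P\times\D_Q\subset\D$.
\begin{enumerate}
\item We have $\dim_\C P_\R^\sigma=e^2$ and $v^\sigma\ne0$.
\item We have $\dim\D-\dim\D_Q=c$.
\item The image of $T_J\D\to V_\R$, $X\mapsto Xv$, contains $Q_\R$ and $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\psi(x,Jx)$ is definite and $W$ is isotropic, so $P_\R=W_\R\oplus JW_\R$. Thus $P_\R$ is a free $E\otimes\C$-module with basis $v$. This gives (1).

An element of $T_J\D$ consists of an element of $T_J\D_P$, an element of $T_J\D_Q$, and an $E$-linear, $\C$-antilinear map $P_\R\to Q_\R$. The last is determined by its value at $v$, which is arbitrary. It contributes $g-w$ to the dimension.

Call a form $b$ balanced if $b(ax,y)=b(x,a^*y)$. The map $X\mapsto\psi(X\cdot,\cdot)$ identifies $T_J\D_P$ with the real parts of the balanced symmetric $\C$-bilinear forms on $P_\R=W\otimes\C$. These correspond to the $*$-invariant linear forms on $E\otimes\C$, so $\dim\D_P=u$. This gives (2).

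For (3), it remains to consider the element of $T_J\D_P$ equal to $1$ on $W_\R$ and to $-1$ on $JW_\R$. It sends $v$ to $v$.
\end{proof}

\section{Transversality and good planes}

We use the following form of the Ax--Schanuel theorem \cite[Theorem 1.1]{MPT}.

\begin{thm}[Mok, Pila, Tsimerman]\label{AS}
Let $\pi:\D\to\Gamma\backslash\D$ be the projection. Let $Y\subset\Gamma\backslash\D$ and $\mathcal W\subset\check\D$ be irreducible algebraic subvarieties, where $\check\D$ is the compact dual. If an irreducible component of $\mathcal W\cap\pi^{-1}(Y)$ has dimension greater than $\dim Y-\codim\mathcal W$, then its image lies in a proper weakly special subvariety.
\end{thm}

Since $G$ is $\Q$-almost simple, a weakly special subvariety through a Hodge generic point is either that point or all of $\Gamma\backslash\D$. Hodge generic points are dense in $\tilde S$.

Fix $o\in\D$, with stabilizer $K\subset G(\R)^+$. The set $\mathcal R=\{\gamma\in G(\R)^+:\gamma o\in\tilde S\}$ is a principal $K$-bundle over $\tilde S$, hence a connected real analytic manifold. For $\gamma\in\mathcal R$, put $T_\gamma=\gamma^{-1}T_{\gamma o}\tilde S\subset T_o\D$.

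\begin{lemma}\label{transverse}
Let $H\subset T_o\D$ be a complex subspace. For $\gamma$ in a dense open subset of $\mathcal R$,
$$\dim(T_\gamma\cap H)=\max(0,\ m-\codim H).$$
\end{lemma}

\begin{proof}
The left side is at least the right side, and it is larger on a closed analytic subset of $\mathcal R$. So it suffices to find one $\gamma$ giving equality.

Identify $T_o\D$ with the abelian subalgebra $\mathfrak g^{-1,1}$ of $\mathrm{Lie}\,G_\C$. Put $\mathcal W=\exp(H)\,o$, a smooth locally closed algebraic subvariety of $\check\D$. The set
$$I=\{(y,\gamma)\in\tilde S\times G(\C):\ y\in\gamma\mathcal W\}$$
is a complex manifold, and its projection to $\tilde S$ is a submersion. The projection to $G(\C)$ has fibres $\tilde S\cap\gamma\mathcal W$, and its differential has kernel $T_y\tilde S\cap T_y(\gamma\mathcal W)$.

Choose $(y,\gamma)$ in an open set where this second projection has constant rank, with $y$ Hodge generic. Near $y$, the fibre is a manifold whose tangent space is the kernel above. By Theorem \ref{AS}, its dimension is $\max(0,m-\codim H)$. Multiplying $\gamma$ on the right by an element of $\exp H$, we may assume that $\gamma o=y$. Then $T_y\tilde S\cap\gamma H$ has the required dimension.

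Write $\gamma=\gamma_0p$, where $\gamma_0\in\mathcal R$ and $p$ fixes $o$. The stabilizer of $o$ in $G(\C)$ acts on $T_o\D$ through the complexification of $K$, in which $K$ is Zariski dense. Our condition is Zariski open in $p$, so we may take $p\in K$.
\end{proof}

In the rest of this section the family is full. Put
$$k=h-2e^2+1\ \text{ if } r\ge2,\qquad k=0\ \text{ if } r=1.$$
In both cases of Theorem \ref{pel}, the hypothesis on $m$ reads $m\ge c+k$.

\begin{definition}
A hyperbolic plane $P$, or a translate of one under $G(\R)^+$, is {\bf good} if there is a point $J\in\tilde S\cap(\D_P\times\D_Q)$ such that:
\begin{enumerate}
\item[(i)] $T_J\tilde S+T_J\D_Q=T_J\D$;
\item[(ii)] for some $x\in Q_\R$, the map $X\mapsto(Xx)^\sigma$ has complex rank at least $k$ on $T_J\tilde S\cap T_J\D_Q$.
\end{enumerate}
\end{definition}

\begin{prop}\label{goodplanes}
If $m\ge c+k$, there is a rational hyperbolic plane $P$ such that $\delta P$ is good for all $\delta$ in a neighbourhood of $1$ in $G(\R)^+$.
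\end{prop}

\begin{proof}
Start with any rational hyperbolic plane $P$. Suppose first that $r\ge2$. Write $Q=P_2\oplus Q_2$ orthogonally, with $P_2$ a hyperbolic plane. Choose a nonzero isotropic vector $x\in P_2$ and a point $o\in\D_P\times\D_{P_2}\times\D_{Q_2}$.

By Lemma \ref{linear}, the subspace $H_1=T_o\D_Q$ has codimension $c$. By the same lemma applied to $Q$, the map $X\mapsto(Xx)^\sigma$ on $H_1$ has rank at least
$$\dim Q_{2,\R}^\sigma+1=h-2e^2+1=k.$$
Its kernel $H_2$ therefore has codimension at least $c+k$ in $T_o\D$. Lemma \ref{transverse} gives $\gamma\in\mathcal R$ with
$$\dim(T_\gamma\cap H_1)=m-c,\qquad\dim(T_\gamma\cap H_2)\le m-c-k.$$
So $\gamma P$ is good, with $J=\gamma o$. If $r=1$, condition (ii) is empty, and we argue with $H_1$ alone.

Condition (i) says that $\tilde S$ is transverse at $J$ to the slice $\{J|_P\}\times\D_Q$. A transverse intersection persists when $\gamma$ moves slightly in $G(\R)^+$, and (ii) persists with it. Hence the set of $\gamma$ for which $\gamma P$ is good is open and nonempty. By real approximation it contains some $\gamma\in G(\Q)$, and we replace $P$ by $\gamma P$.
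\end{proof}

\section{Chern classes and good reduction}

This section is independent of the preceding ones. Let $Z$ be a smooth connected quasiprojective variety, and $B\to Z$ a polarized abelian scheme with a level $3$ structure. Let $F\subset\End(B)\otimes\Q$ be a field stable under the Rosati involution, and let $\sigma:F\to\C$ be an embedding.

Write $\mathcal H$ for the flat bundle with fibres $H_1(B_z,\C)$, $\mathcal F\subset\mathcal H$ for its Hodge subbundle, and $\LL=\mathcal H/\mathcal F$ for the bundle of Lie algebras. As a smooth complex bundle, $\LL$ is $(H_1(B_z,\R),J)$. The eigenbundle $\LL^\sigma$ is a holomorphic direct summand, orthogonal to the other eigenbundles for the Hodge metric. Let $n$ be its rank.

Let $\bar Z$ be a smooth projective compactification with simple normal crossing boundary. We choose it so that the classifying map extends to a morphism into a smooth toroidal compactification. The local monodromies are unipotent, and the bundles above have canonical extensions, which we denote with a bar \cite{Sch}. For a boundary component $D$, let $N_D$ be the logarithm of the local monodromy on $H_1(B_z,\Q)$.

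\begin{lemma}\label{vanishing}
If $k>n-\rk(N_D)/[F:\Q]$, then $c_k(\bar\LL^\sigma)$ restricts to zero in $H^{2k}(D,\R)$.
\end{lemma}

\begin{proof}
Take any point of $D$. Let $N_1=N_D,N_2,\dots,N_l$ be the monodromy logarithms of the boundary components through it, and put $N=\sum N_j$. We recall three facts about the limit mixed Hodge structure \cite{Sch}. First, $N^2=0$. Second, the symmetric forms $\psi(N_j\cdot,\cdot)$ are semidefinite and have the same sign. Third, $\im N$ is of type $(-1,-1)$, so its complexification meets the fibre of $\bar{\mathcal F}$ trivially.

By the second fact, $\ker N\subset\ker N_j$ and $\im N_j\subset\im N$ for all $j$. Hence $\im N_1$ is killed by every $N_j$. It follows that $\im N_D$ defines a local system $\mathbb I$ on a neighbourhood of the whole of $D$, and that $\mathbb I\otimes\mathcal O$ is a subbundle of $\bar{\mathcal H}$. By the third fact, $\mathbb I\otimes\mathcal O_D\to\bar\LL|_D$ is injective on every fibre.

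Taking $\sigma$-parts, we see that $\bar\LL^\sigma|_D$ has a flat subbundle of rank $\rk(N_D)/[F:\Q]$. So its real Chern classes are those of the quotient, which has rank less than $k$.
\end{proof}

\begin{lemma}\label{positive}
The Chern form $c_k((\LL^\sigma)^*)$ of the Hodge metric is strongly positive. Its restriction to a complex subspace $T\subset T_zZ$ is nonzero if, for some $x\in H_1(B_z,\R)$, the map $t\mapsto(dJ(t)x)^\sigma$ has rank at least $k$ on $T$.
\end{lemma}

\begin{proof}
The polarization identifies $\LL^*$ with $\mathcal F$. Choose a unitary basis $(e_a)$ of $\mathcal F_z$ whose first $n$ vectors span $(\LL^\sigma_z)^*$. Let $\theta_{ab}=\psi(\nabla e_a,e_b)$ be the second fundamental form, a symmetric matrix of $(1,0)$-forms. By Griffiths' formula \cite{Gr}, the curvature matrix of $(\LL^\sigma)^*$ is, up to transposition,
$$\Theta_{ab}=\sum_j\theta_{aj}\wedge\bar\theta_{bj},\qquad a,b\le n.$$
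For $\xi=\sum\xi_je_j$, put $\theta_a(\xi)=\sum_j\theta_{aj}\xi_j$. Let $\mu$ be the standard Gaussian measure on $\mathcal F_z$. For every subset $\alpha\subset\{1,\dots,n\}$,
\begin{equation}\label{wick}
\det(i\Theta_{ab})_{a,b\in\alpha}=\int\bigwedge_{a\in\alpha}i\,\theta_a(\xi)\wedge\overline{\theta_a(\xi)}\ d\mu(\xi).
\end{equation}
Indeed, the Gaussian integral is a sum over the bijections matching the factors $\xi$ with the factors $\bar\xi$. Reordering the barred one-forms according to a bijection produces its sign, and this gives the expansion of the determinant.

The Chern form is $(2\pi)^{-k}$ times the sum of \eqref{wick} over $|\alpha|=k$, so it is strongly positive. Now take $\xi=x+iJx$. Then $\nabla\xi=i\,(dJ)x$, and the forms $\theta_a(\xi)$ with $a\le n$ are the coordinates of its image in $\LL^\sigma$. By hypothesis, $k$ of them are independent on $T$. The corresponding integrand is nonzero on $T$ near this $\xi$.
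\end{proof}

\begin{prop}\label{reduction}
Let $f:\bar Z\to C$ be a morphism onto a smooth projective curve, and let $t_0\in C$ be a point whose fibre lies in the boundary. Suppose that $df\neq0$ at some $z\in Z$, and that $T=\ker d_zf$ satisfies the rank condition of Lemma \ref{positive}. Then $f^{-1}(t_0)$ has a component $D$ with
$$\rk N_D\le[F:\Q]\,(n-k).$$
\end{prop}

\begin{proof}
The hypothesis is open in $z$. So we may assume that the fibre $\bar Z_t$ through $z$ is smooth and meets the boundary in a normal crossing divisor. Let $\omega$ be a K\"ahler form on $\bar Z$, and put
$$\eta=c_k((\bar\LL^\sigma)^*)\cdot\{\omega\}^{\dim Z-1-k}.$$
The Hodge metric is good along the boundary in Mumford's sense \cite[Theorem 3.1]{Mu}, and goodness passes to pull-backs and to orthogonal direct summands. The Chern forms of a good metric are integrable and represent the Chern classes \cite[Theorem 1.4]{Mu}. Lemma \ref{positive} therefore gives $\eta\cdot\bar Z_t>0$.

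The divisor $f^*(t_0)$ is cohomologous to $\bar Z_t$, so $\eta\cdot D\ne0$ for one of its components $D$. We conclude by Lemma \ref{vanishing}.
\end{proof}

\section{Unipotent elements in the monodromy group}

We return to a full simple family $S\subset\Gamma\backslash\D$.

\begin{prop}\label{unipotents}
Let $P$ be a good rational hyperbolic plane, and let $W\subset P$ be any isotropic $E$-line. For every $N\in\mathfrak u(W)$, some positive power of $\exp N$ belongs to $\Lambda$.
\end{prop}

\begin{proof}
Let $J$ be a point as in the definition of a good plane, and let $\Gamma'$ be the stabilizer of $P$ in $\Gamma$. Consider the preimage of $S$ under the morphism
$$\Gamma'\backslash(\D_P\times\D_Q)\to\Gamma\backslash\D.$$
By (i), it is smooth at the class $z$ of $J$. Let $Z_0$ be the smooth locus of its irreducible component through $z$. The monodromy group of $Z_0$, computed at $J$, is a subgroup $\Lambda'$ of $\Lambda\cap\Gamma'$.

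Again by (i), the period map of the summand $P$ is a submersion at $z$, and its kernel there is $T_J\tilde S\cap T_J\D_Q$. In particular this period map is dominant. So the restriction $\Gamma_P$ of $\Lambda'$ to $P$ is a neat arithmetic group, and we have a morphism
$$\varphi:Z_0\to S_P=\Gamma_P\backslash\D_P.$$

Choose a smooth projective toroidal compactification $\bar S_P$ \cite{AMRT}. The line $W$ defines a cusp of $\D_P$, whose stabilizer has unipotent radical $U(W)$. The rays of a maximal cone at this cusp span $\mathfrak u(W)$. Hence there is a basis $N_1,\dots,N_u$ of $\mathfrak u(W)$ such that each $\exp N_i$ is conjugate in $\Gamma_P$ to a positive power of the loop around a boundary divisor $\Delta_i$. Since $U(W)$ is commutative, it suffices to treat $N=N_i$.

By Bertini's theorem, there is a smooth connected projective curve $C\subset\bar S_P$ which passes through $\varphi(z)$ and meets $\Delta_i$ transversally at a general point $t_0$. The preimage $\varphi^{-1}(C)$ is smooth at $z$. Let $Z$ be the smooth locus of its component through $z$. The summand $Q$ defines a polarized abelian scheme $B\to Z$ with a level $3$ structure and an action of $E$ up to isogeny. Choose $\bar Z$ as in the previous section, so that $\varphi$ extends to $f:\bar Z\to C$.

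We claim that $f^{-1}(t_0)$ has a component $D$ with $N_D=0$ on $Q$. For any component $D$, the image of $N_D$ on $Q$ is a totally isotropic $E$-subspace. If $r=1$, then $Q$ is anisotropic, so every $D$ will do. If $r\ge2$, condition (ii) lets us apply Proposition \ref{reduction}, with $n=h-e^2$. It gives a component with
$$\rk(N_D|_Q)\le[F:\Q]\,(h-e^2-k)=[F:\Q]\,(e^2-1)<w.$$
A nonzero $E$-subspace has dimension at least $w$ over $\Q$, so the claim follows.

A loop around $D$ thus gives an element $\lambda\in\Lambda'$ which is the identity on $Q$. This loop maps to a positive power of the loop around $t_0$. So a power of $\lambda|_P$ is conjugate in $\Gamma_P$ to a positive power of $\exp N_i$. The map $\Lambda'\to\Gamma_P$ is onto, so we can carry out this conjugation in $\Lambda'$. The resulting element is still the identity on $Q$, and it is therefore a positive power of $\exp N_i$ on all of $V$.
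\end{proof}

\section{Proof of the main theorems}

We need the following result \cite{Ra,V1}, stated in this form in \cite[Theorem 1]{V3}. The case of $\SL_2$ over a number field is due to Vaserstein \cite{Va}.

\begin{thm}[Raghunathan, Venkataramana]\label{RV}
Let $G$ be a $\Q$-almost simple group of real rank at least $2$. Let $R$ and $R'$ be the unipotent radicals of two opposite proper parabolic $\Q$-subgroups. A subgroup of $G(\Z)$ which contains finite index subgroups of $R(\Z)$ and $R'(\Z)$ has finite index in $G(\Z)$.
\end{thm}

\subsection{The case of full families}

\begin{proof}[Proof of Theorem \ref{pel}]
Take $P=Ev\oplus Ev'$ as in Proposition \ref{goodplanes}, and put $W=Ev$, $W'=Ev'$. The cocharacter with weights $1,0,-1$ on $W,Q,W'$ defines two opposite parabolic subgroups of $G$. Their unipotent radicals $R$ and $R'$ have Lie algebras
$$\mathfrak u(W)\oplus(v\odot Q)\qquad\text{and}\qquad\mathfrak u(W')\oplus(v'\odot Q).$$
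We identify $R/U(W)$ with $Q$ by $y\mapsto\exp(v\odot y)$. Let $Q_\Lambda\subset Q$ be the $\Q$-span of the image of $\Lambda\cap R$. We show that $Q_\Lambda=Q$.

{\it The case $r\ge2$.} Let $y\in Q$ be isotropic and let $t$ be a small nonzero rational number. The element $\delta=\exp(\pm t\,v'\odot y)$ sends $v$ to $v\pm ty$, and $\delta P$ is good. By Proposition \ref{unipotents}, for some $l\ge1$ the group $\Lambda$ contains both elements
$$\exp\bigl(l\,(v\pm ty)\odot(v\pm ty)\bigr).$$
They commute, because $Ev+Ey$ is totally isotropic. Their quotient is $\exp(4lt\,v\odot y)$, so $y\in Q_\Lambda$. The space $Q$ contains a hyperbolic plane, hence is spanned by its isotropic vectors. So $Q_\Lambda=Q$.

{\it The case $u\ge2$.} Choose $a\in E^+\setminus\Q$. The field $F_1=\Q(a)$ is contained in $E^+$. It is totally real, since $*$ is positive, and it has degree at least $2$. So it has a unit $\varepsilon$ of infinite order.

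The group $\SL_2(F_1)$ acts on $F_1v\oplus F_1v'$. Extend this action $E$-linearly to $P$, and by the identity to $Q$. This embeds $\mathrm{Res}_{F_1/\Q}\SL_2$ in $G$, and its two root subgroups lie in $U(W)$ and $U(W')$. By Proposition \ref{unipotents} and Theorem \ref{RV}, the group $\Lambda$ contains an arithmetic subgroup of $\SL_2(F_1)$. In particular it contains a power of the element $\tau$ defined by
$$\tau v=\varepsilon v,\qquad\tau v'=\varepsilon^{-1}v',\qquad\tau|_Q=1.$$

Let $y\in Q$ be small and put $\delta=\exp(v\odot y)$. The same argument applies to the good plane $\delta P$. So $\tau^l$ and $\delta\tau^l\delta^{-1}$ both lie in $\Lambda$ for some $l\ge1$. Conjugation by $\tau$ acts on $R/U(W)=Q$ as multiplication by $\varepsilon$, because $(\varepsilon v)\odot y=v\odot(\varepsilon y)$. Hence the commutator $\delta\tau^l\delta^{-1}\tau^{-l}\in\Lambda\cap R$ has image $(1-\varepsilon^l)y$. Now $Q_\Lambda$ is stable under $\varepsilon^l$, so it is a vector space over the field $\Q(\varepsilon^l)$. Therefore $y\in Q_\Lambda$, and again $Q_\Lambda=Q$.

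In both cases $\Lambda$ also contains a lattice of $U(W)$, by Proposition \ref{unipotents}. So $\Lambda\cap R$ has finite index in $R(\Z)$. By symmetry the same holds for $R'$. The group $G$ is $\Q$-almost simple by Proposition \ref{structure}. Its real rank is at least $2$: in the first case it has $\Q$-rank at least $2$, and in the second it contains $\mathrm{Res}_{F_1/\Q}\SL_2$. Theorem \ref{RV} shows that $\Lambda$ is arithmetic.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{main}]
Since $h\ge1$, we have $m\ge g$ under either hypothesis. If $\dim\D\le g$, then $S$ is Zariski open in $\Gamma\backslash\D$, and $\Lambda=\Gamma$. So assume that $\dim\D>g$. By Proposition \ref{structure}, the family is full. Moreover $r\ge1$, since the positive weight spaces of a nontrivial rational cocharacter of $G$ are totally isotropic $E$-subspaces.

If $r\ge2$, then $G$ has $\Q$-rank at least $2$. So $m\ge g+h-1\ge c+h-2e^2+1$, and Theorem \ref{pel}(1) applies. If $r=1$ and $u\ge2$, then $m\ge g\ge c$, and Theorem \ref{pel}(2) applies.

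It remains to exclude the case $r=u=1$, in which $Q$ is anisotropic. Albert's classification leaves three possibilities.
\begin{itemize}
\item $E=\Q$. Then $c=g$ and $Q=0$.
\item $E$ is imaginary quadratic. Then $c=g-1$. By Meyer's theorem, $Q$ is definite or has rank at most $2$ over $E$, so $\dim\D_Q\le1$.
\item $E$ is a definite quaternion algebra over $\Q$. Then $c=g-3$. Skew-Hermitian forms of rank at least $4$ over $E$ are isotropic \cite[Chapter 10, \S\S3--4]{Sc}. So $\D_Q$ is the domain of $\mathrm{SO}^*(2j)$ with $j\le3$, and $\dim\D_Q\le3$.
\end{itemize}
In each case Lemma \ref{linear} gives $\dim\D=c+\dim\D_Q\le g$, contrary to our assumption.
\end{proof}

\subsection{Two consequences}

\begin{cor}\label{unitary}
Consider a Shimura variety attached to a Hermitian space of signature $(p,q)$, $p\ge q\ge2$, over an imaginary quadratic field. Let $S$ be a smooth connected locally closed subvariety whose monodromy is Zariski dense in $\mathrm{SU}(p,q)$. If $\dim S\ge p+2q-2$, this monodromy is arithmetic.
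\end{cor}

\begin{proof}
If $p=2$, then $S$ is open. Otherwise Meyer's theorem, applied twice, gives $r\ge2$. Apply Theorem \ref{pel}(1) with $g=p+q$, $w=2$, $u=e=1$ and $h=q$.
\end{proof}

\begin{cor}\label{curves}
A family of smooth projective curves of genus $g\ge2$ over a smooth connected base, with at least $2g-1$ moduli, has monodromy of finite index in $\Sp_{2g}(\Z)$. For every $g\ge 2$, this fails with $2g-2$ in place of $2g-1$.
\end{cor}

\begin{proof}
By Torelli's theorem, the family of Jacobians has $m\ge2g-1$. Jacobians with nontrivial endomorphisms have at most $2g-2$ moduli \cite{CGT}, so $E=\Q$ and $h=g$. A complete family of curves of compact type has at most $2g-3$ moduli \cite{Di}, so the family of Jacobians degenerates. Since $\dim\D>g$, Proposition \ref{structure} gives $G=\Sp(V)$, and Theorem \ref{main} applies.

Double covers of elliptic curves have $2g-2$ moduli, and their monodromy preserves a subspace of dimension $2$. This proves the last assertion.
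\end{proof}

\end{document}
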